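\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}{\z@}{1ex}{-\fontdimen2\font}{\bfseries}}
\makeatother

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}_2^+\bR}

\title{An Icosahedral Affine Invariant Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

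\begin{document}

\begin{abstract}
We prove that the orbit closure of the unfolding of the $(3,4,13)$ triangle has dimension four, as conjectured by Delecroix, R\"uth and Wright.
It is a primitive affine invariant manifold of rank two in genus eight, with field of definition $\bQ(\sqrt5)$.
The proof constructs a family of curves with real multiplication and split mixed Hodge structure, of the largest dimension that these conditions allow.
The curves are covers of the sphere whose fibers are icosahedra.
\end{abstract}

\maketitle

\section{Introduction}

A translation surface is a compact Riemann surface $X$ together with a nonzero holomorphic $1$-form $\omega$.
Fixing the orders $\kappa$ of the zeros gives a stratum $\cH(\kappa)$, on which the relative periods of $\omega$ are local coordinates.
The group $\GL$ acts on the stratum through the real and imaginary parts of the periods.
A polygon with rational angles unfolds to a translation surface, and much of the billiard dynamics in the polygon is governed by the orbit closure of the unfolding.

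By the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, every orbit closure $\cM$ is an \emph{affine invariant manifold}: it is cut out locally by real linear equations in the periods.
The smallest field containing the coefficients is the \emph{field of definition} \cite{Wright_field}.
The image of the tangent space in absolute cohomology is symplectic \cite{AEM}, and half of its dimension is the \emph{rank}.

Mirzakhani conjectured that orbit closures of rank at least two come from strata of abelian or quadratic differentials by taking covers (see \cite[\S17]{Wright_tour}).
Six exceptions were found by Eskin, McMullen, Mukamel and Wright \cite{MMW,EMMW}.
All six are built from dihedral covers of the sphere.

Delecroix, R\"uth and Wright \cite{DRW} then found a further candidate by computer.
It comes from the triangle with angles $3\pi/20$, $4\pi/20$ and $13\pi/20$, whose unfolding lies in the $17$-dimensional stratum $\cH(12,2)$.
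They conjectured that its orbit closure has dimension only four.
We prove this conjecture (see Theorem~\ref{thm:main}).

\begin{theorem}
\label{thm:intro_main}
The orbit closure of the unfolding of the $(3,4,13)$ triangle is an affine invariant manifold $\cM\subset\cH(12,2)$ of dimension $4$ and rank $2$, with field of definition $\bQ(\sqrt5)$.
No surface in $\cM$ is a translation cover of a surface of smaller genus.
\end{theorem}

In particular, $\cM$ is not obtained from a stratum, or from one of the six dihedral examples, by a covering construction.
The triangle is half of a quadrilateral, and the theorem extends to the deformations of this quadrilateral.

\begin{corollary}[see \S\ref{subsec:consequences}]
\label{cor:quad}
Every quadrilateral with angles $2\pi/10$, $2\pi/10$, $3\pi/10$, $13\pi/10$ unfolds to a surface in $\cM$.
With finitely many exceptions up to similarity, the orbit closure of this surface is $\cM$.
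\end{corollary}

Our starting point is Filip's description of affine invariant manifolds \cite{Filip}, which extends M\"oller's results on Teichm\"uller curves \cite{Moller}.
Over such a manifold a factor of the Jacobian has real multiplication, and an associated mixed Hodge structure on relative cohomology splits.
These conditions are algebraic and confine the periods to a linear subspace.
The locus that they define is invariant when it is as large as that subspace.
The conjecture therefore amounts to finding enough deformations of the unfolding which keep both the real multiplication and the splitting.

Invariance was proved by dimension counts of this kind by McMullen for Prym eigenforms \cite{McMullen}, and again in \cite{MMW,EMMW}.
Real multiplication coming from correspondences on a branched cover was studied by Ellenberg \cite{Ellenberg}.
The idea of deforming a cyclic cover to a dihedral one with Chebyshev polynomials, which we use at two of the four branch points, is from \cite{EMMW}.
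Apisa \cite{Apisa}, following ideas of \cite{DRW}, reconstructed the dihedral examples from Hurwitz spaces.

The new ingredient here is the symmetry group of the icosahedron (see \S\ref{subsec:consequences}).

\begin{theorem}
\label{thm:intro_ico}
Let $(X,\omega)$ be a general point of $\cM$, and let $12p+2q$ be the divisor of $\omega$.
Let $\omega,\alpha$ be a basis of the holomorphic $1$-forms whose classes are tangent to $\cM$.
Then $\alpha/\omega:X\to\bP^1$ has polar divisor $10p+2q$.
Its monodromy group is $A_5\times\bZ/2$, acting on the twelve sheets as on the vertices of an icosahedron.
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item[(i)] The icosahedron cannot be seen on the polygons themselves.
There $\alpha/\omega$ has no pole at $q$, and it is a cyclic cover of degree $10$.
Its sheets are the ten vertices around the equator.
The two sheets for the north and south poles have shrunk to the point $q$.
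\item[(ii)] The dimension count is as follows.
We construct a $5$-parameter family of curves with an involution, each carrying a plane of odd eigenforms.
Asking an odd form to vanish on $12p+2q$ is seven conditions.
For eigenforms, three of them imply the other four, and this leaves $5+2-3=4$ parameters.
\end{itemize}
\end{remark}

\paragraph{Outline of the paper.}
Section~\ref{sec:unfolding} describes the unfolding and shows that its orbit is not closed.
Section~\ref{sec:splitting} recalls the relevant splitting of mixed Hodge structures and the resulting criterion for invariance.
Section~\ref{sec:RM} is the core of the paper and constructs the deformations with real multiplication.
Section~\ref{sec:closure} imposes the conditions on the zeros and deduces the theorems.
No step relies on a computer calculation.

\paragraph{Conventions.}
Dimensions of varieties are complex.
Local arguments take place in orbifold charts, where the cohomology groups of nearby surfaces are identified by parallel transport.
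Affine invariant manifolds may have self-intersections.

\section{The unfolding of the triangle}
\label{sec:unfolding}

This section describes the unfolding twice, as a cyclic cover and as a union of polygons.
The first description singles out the future tangent space of $\cM$.
The second gives a lower bound for the orbit closure.

\subsection{The cyclic cover}

\paragraph{Setup.}
Put $\epsilon=e^{\pi i/5}$.
Let $(X_0,\omega_0)$ be the compact Riemann surface and $1$-form given by
\begin{equation}
\label{eqn:X0}
y^{10}=z(1-z^2)^4,\qquad \omega_0=\frac{y^3\,dz}{z(1-z^2)^2}.
\end{equation}
The substitution $w=z^2$ turns $2\omega_0$ into $w^{3/20-1}(1-w)^{4/20-1}dw$, which is the Schwarz--Christoffel form of the triangle.
The surface $X_0$ is the cover of degree $20$ of the $w$-sphere on which this form becomes single-valued.
So $(X_0,\omega_0)$ is the unfolding, up to a scalar.

The map $z$ is a cyclic cover of degree $10$, with deck transformation $\tau(y,z)=(\epsilon y,z)$.
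There is one point $q$ over $0$, one point $p$ over $\infty$, and two points over each of $\pm1$.
The genus is $8$, and the divisor of $\omega_0$ is $12p+2q$.

The function $y/z$ has a simple zero at $p$.
Hence there is a coordinate $t$ at $p$ with
\begin{equation}
\label{eqn:t}
z=t^{-10},\qquad t\circ\tau=\epsilon t.
\end{equation}

\paragraph{The endomorphism.}
On $H^1(X_0;\bZ)$ define
\begin{equation}
\label{eqn:theta}
\theta=\sum_{j=\pm1,\pm2}(\tau^j)^*.
\end{equation}
It is self-adjoint for the intersection form.
Let $H^1_k\subset H^1(X_0;\bC)$ be the subspace where $\tau^*=\epsilon^k$.
Then $\theta$ acts on $H^1_k$ by the scalar
\begin{equation}
\label{eqn:thetak}
\theta_k=2\cos\frac{k\pi}5+2\cos\frac{2k\pi}5=
\begin{cases}
\sqrt5 & k\equiv\pm1,\\
-\sqrt5 & k\equiv\pm3,\\
-1 & k\equiv\pm2,\pm4,\\
0& k\equiv5,
\end{cases}
\end{equation}
where the congruences are modulo $10$.

\begin{proposition}
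\label{prop:H}
We have $(\theta^2-5)(\theta+1)=0$.
The space $H=\ker(\theta+\sqrt5)\subset H^1(X_0;\bC)$ has dimension $4$, and $\tau^5$ acts on it by $-1$.
The holomorphic forms in $H$ are spanned by $\omega_0$ and $z\omega_0$.
\end{proposition}

\begin{proof}
The quotient $X_0/\langle\tau^2\rangle$ is a sphere with coordinate $\sqrt z$, so $H^1_0=H^1_5=0$.
For the other $k$, the space $H^1_k$ is the cohomology of a rank one local system on a sphere with four punctures, nontrivial at each of them.
It therefore has dimension $2$.
By \eqref{eqn:thetak} we get the equation for $\theta$, and $H=H^1_3\oplus H^1_{-3}$.
The holomorphic forms $\omega_0$ and $z\omega_0$ span $H^1_3$, and their conjugates span $H^1_{-3}$.
\end{proof}

\subsection{Two cylinders}

A surface with closed orbit has a lattice stabilizer, by a theorem of Smillie (see \cite{SW}).
By Veech \cite{Veech}, parallel cylinders on such a surface have commensurable moduli.

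\begin{proposition}
\label{prop:not_closed}
The surface $(X_0,\omega_0)$ has two parallel cylinders whose moduli have ratio $(5+\sqrt5)/2$.
In particular, its orbit is not closed.
\end{proposition}

\begin{proof}
Angles in this proof are in degrees.
Call the vertices of the triangle $Q,O,P$, with angles $27,36,117$, and scale so that $|QP|=1$.
The $40$ triangles of the unfolding pair up along $OQ$ into $20$ convex kites $OPQP'$.
Cut each kite along $PP'$.
The halves containing $O$ form four regular pentagons.
The halves containing $Q$ form a polygon $K$ with $20$ sides, which winds three times around its center $q$.

Rotate so that the vertices of $K$ are at polar angles $90+54j$.
The outward normals of its sides are distinct modulo $360$.
Write $S_\nu$ for the side with normal $\nu$; its endpoints are at polar angles $\nu\pm27$.
The pentagon attached to $S_\nu$ has the sides $S_{\nu+72j}$.

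Let $I^+$ be the vertical segment from $q$ up to the common vertex of $S_{63}$ and $S_{117}$.
Let $I^-$ be the vertical segment from $q$ down to the common vertex of $S_{243}$ and $S_{297}$.
These two vertices are opposite in $K$, so a reflection of the surface fixes both segments.

Put $x_0=\sin72-\sin54\approx0.142$ and $x_1=1-\sin36\approx0.412$.
For $x_0<x<1/2$, follow the horizontal trajectory which leaves $I^+$ to the right at height $x-x_0$ above $q$.
\begin{enumerate}
\item It crosses $K$ to $S_9$, whose lower end is at height $-\sin18$.
\item It enters a pentagon whose lowest vertex is common to $S_{81}$ and $S_{153}$.
The side $S_{81}$ has vertical extent $x_0$ and ends at the lower end of $S_9$.
So the trajectory runs at height $x+\sin18$ above the lowest vertex.
This is less than the vertical extent $\sin54$ of $S_{153}$, so it leaves through $S_{153}$.
\item It crosses $K$ at height $x+\sin18$ to $S_{45}$, whose lower end is at height $\sin18$.
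\item It enters a pentagon whose lowest vertex is common to $S_{45}$ and $S_{117}$, at height $x$ above that vertex.
The side $S_{117}$ has vertical extent $x_1$, and the side above it is $S_{189}$.
\item If $x<x_1$, it leaves through $S_{117}$ and meets $I^+$.
If $x>x_1$, it leaves through $S_{189}$, runs at height $x-1$ in $K$, and meets $I^-$.
\end{enumerate}
In both cases the segment and its mirror image form a closed geodesic.
The trajectory hits a zero of $\omega_0$ for $x=x_0,x_1,1/2$.
We obtain two maximal cylinders, of heights $h_1=x_1-x_0$ and $h_2=1/2-x_1$.

Adding the horizontal displacements between the lower ends of the segments crossed gives the circumferences:
\begin{align*}
w_1/2&=\cos18+(\sin36+\sin18)+(1+\cos18)+0+\cos36,\\
w_2/2&=\cos18+(\sin36+\sin18)+(1+\cos18)+\cos36+\cos36.
\end{align*}
Let $\varphi=2\cos36$ be the golden ratio and $r=\sin36$.
Then $\cos18=\varphi r$, $2\sin18=\varphi-1$ and $4r^2=3-\varphi$.
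It follows that
\begin{align*}
w_1&=(1+2\varphi)(1+2r), & w_2&=w_1+\varphi=2r\,w_1,\\
h_2&=r-\tfrac12, & h_1&=1+\tfrac\varphi2-\varphi^2r=2\varphi^2r\,h_2.
\end{align*}
The ratio of the moduli $h_i/w_i$ is $4\varphi^2r^2=\varphi+2$.
\end{proof}

\section{Splitting and invariance}
\label{sec:splitting}

This section specializes Filip's algebraic description of affine invariant manifolds \cite[\S5]{Filip} to our situation.
The splitting comes from an involution here, so the argument is short and we give it in full.

\paragraph{Setup.}
For $(X,\omega)\in\cH(12,2)$ write $12p+2q$ for the divisor of $\omega$.
Relative cohomology is an extension of mixed Hodge structures
\begin{equation}
\label{eqn:ses}
0\to W_0\to H^1(X,\{p,q\})\xrightarrow{\ \pi\ }H^1(X)\to0,
\end{equation}
where $W_0$ is the reduced cohomology of $\{p,q\}$.

\begin{definition}
\label{def:N}
Let $\cN\subset\cH(12,2)$ be the set of $(X,\omega)$ which admit a pair $(\iota,\theta)$ as follows.
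\begin{itemize}
\item[(i)] $\theta$ is a self-adjoint endomorphism of the Jacobian with $(\theta^2-5)(\theta+1)=0$.
The space $H=\ker(\theta+\sqrt5)\subset H^1(X;\bC)$ has dimension $4$ and contains $\omega$.
\item[(ii)] $\iota$ is a holomorphic involution of $X$ which acts on $H$ by $-1$.
\end{itemize}
\end{definition}

\paragraph{The splitting.}
Since $\iota^*\omega=-\omega$ and the two zeros have different orders, $\iota$ fixes $p$ and $q$.
It therefore acts trivially on $W_0$, and $\pi$ is an isomorphism on the $(-1)$-eigenspaces of $\iota$.
The inverse isomorphism is rational, and it takes the absolute class of an odd holomorphic form to its relative class.
Thus \eqref{eqn:ses} splits over the odd part of $H^1(X)$, as a sequence of mixed Hodge structures.

Let $T(\iota,\theta)\subset H^1(X,\{p,q\};\bC)$ be the image of $H$ under this splitting.
It has dimension $4$, it is defined over $\bQ(\sqrt5)$, and it contains the relative class of $\omega$.

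\begin{proposition}
\label{prop:criterion}
The set $\cN$ is a closed algebraic subvariety of dimension at most $4$.
Any irreducible component of dimension $4$ is an affine invariant manifold.
Its tangent spaces are of the form $T(\iota,\theta)$, its rank is $2$, and its field of definition is $\bQ(\sqrt5)$.
\end{proposition}

\begin{proof}
The endomorphisms in Definition~\ref{def:N} have Rosati norm $\operatorname{tr}\theta^2\le80$.
In a family of polarized abelian varieties, the endomorphisms of bounded norm form a scheme which is finite over the base.
The same holds for the automorphisms in a family of smooth curves of genus $8$.
The remaining conditions are closed.
So the tuples $(X,\omega,\iota,\theta)$ form a variety which is finite over the stratum, and its image $\cN$ is closed and algebraic.

Fix a point of $\cN$.
By finiteness, every pair $(\iota,\theta)$ on a nearby surface is the parallel transport of one of the finitely many pairs at this point.
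Hence in period coordinates $\cN$ is locally contained in a finite union of subspaces $T(\iota,\theta)$.
This bounds the dimension.

In a component of dimension $4$, every local branch must be open in one of these real subspaces.
Such a component is preserved near each of its points by a neighborhood of the identity in $\GL$.
It is also closed, so it is invariant.
Its rank is $\frac12\dim H=2$.
Its field of definition is not $\bQ$, since $H$ contains no nonzero rational vector.
\end{proof}

By Proposition~\ref{prop:H} the unfolding belongs to $\cN$, with $\iota=\tau^5$.
It remains to see that $\cN$ has dimension $4$ at this point.

\section{Real multiplication from the icosahedron}
\label{sec:RM}

In this section we deform the cover $z:X_0\to\bP^1$ near its three finite branch points.
The automorphism $\tau$ does not survive the deformation.
The main result is that the endomorphism $\theta$ does.

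\subsection{Two local models}

\paragraph{The icosahedron.}
Label the vertices of an icosahedron by $N$, $S$ and $j\in\bZ/10$.
The vertex $j$ is adjacent to $j\pm1$ and $j\pm2$, and also to $N$ if $j$ is even and to $S$ if $j$ is odd.
We realize the vertices as linear forms on $\bC^3$:
\[
\ell_N=-\ell_S=\sqrt5\,x_0,\qquad \ell_j=(-1)^jx_0+\epsilon^jx_1+\epsilon^{-j}x_2.
\]
The Euclidean space is given by $x_0\in\bR$ and $x_2=\overline{x_1}$.

The symmetry group $W=A_5\times\{\pm1\}$ is generated by reflections.
Its ring of invariants is a polynomial ring with generators of degrees $2$, $6$ and $10$ (see \cite[Chapter 3]{Humphreys}).
Define the invariants $a,b,e_4,e_6,e_8,w$ by $b=\ell_N\ell_0\ell_2\ell_4\ell_6\ell_8$ and
\begin{equation}
\label{eqn:jacobi}
\prod_{v}(\zeta-\ell_v)=\zeta^{12}+a\zeta^{10}+e_4\zeta^8+e_6\zeta^6+e_8\zeta^4-w\zeta^2+b^2,
\end{equation}
where $v$ ranges over the twelve vertices.
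As a polynomial in $\zeta^2$ this is the Jacobi sextic studied by Klein \cite{Klein}.

The product $b$ contains one vertex from each antipodal pair, so $W$ acts on it by a character.
This character is trivial because $A_5$ is perfect and $b$ has even degree.
The polynomial $a$ is a nonzero multiple of the Euclidean quadratic form, hence irreducible, so $b$ is not a multiple of $a^3$.
At a point $(0,x_1,0)$ the polynomial \eqref{eqn:jacobi} equals $\zeta^2(\zeta^{10}-x_1^{10})$, so there $a=b=0$ and $w=x_1^{10}$.

It follows that $a,b,w$ generate the invariants and identify $\bC^3/W$ with $\bC^3$.
For degree reasons $e_4,e_6,e_8$ are polynomials in $a$ and $b$ alone.
Our first local model is the family of even functions
\begin{equation}
\label{eqn:R}
R_{a,b}(\zeta)=\zeta^{10}+a\zeta^8+e_4\zeta^6+e_6\zeta^4+e_8\zeta^2+\frac{b^2}{\zeta^2}.
\end{equation}

Suppose $b\neq0$.
The solutions of $R_{a,b}(\zeta)=w$ are the twelve numbers $\ell_v(x)$, where $x$ is any point with invariants $(a,b,w)$.
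Since $x$ is unique up to $W$, each regular fiber of $R_{a,b}$ is canonically the vertex set of an icosahedron.
The adjacency relation is locally constant in $w$.

\paragraph{The pentagon.}
The second local model is the Chebyshev polynomial
\[
T_c(\xi)=\xi^5-5c\,\xi^3+5c^2\xi,\qquad T_c(u+c/u)=u^5+(c/u)^5.
\]
A regular fiber consists of the points $\epsilon^{2m}u+\epsilon^{-2m}c/u$ with $m\in\bZ/5$.
The monodromy acts on the index by maps of the form $m\mapsto\pm m+m_0$.
For $c\neq0$ the four critical points are simple.

\subsection{The family}

\paragraph{Setup.}
Let $D_0,D_+,D_-$ be the open disks of radius $1/3$ about $0,1,-1$.
Let $X^\circ\subset X_0$ be the preimage of their complement in $\bP^1$.
This is a compact surface with five boundary circles.
It contains $p$ and is preserved by $\tau$.

The disk over $D_0$ has the coordinate $\zeta=y(1-z^2)^{-2/5}$, with $z=\zeta^{10}$ and $\zeta\circ\tau=\epsilon\zeta$.
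The two disks over $D_\pm$ have coordinates $\xi$ with $z=\pm1+\xi^5$.
They are exchanged by $\tau^5$, and we choose the coordinates so that $\xi\circ\tau^5=\xi$.

Let $B\subset\bC^5$ be a small polydisk about the origin, with coordinates
\[
s=(a,b,c_+,c_-,d).
\]
We keep the function $z$ on $X^\circ$ and replace it on the five disks by
\begin{equation}
\label{eqn:fs}
f_s=
\begin{cases}
R_{a,b}(\zeta)&\text{over }D_0,\\
1+d+T_{c_+}(\xi)&\text{over }D_+,\\
-1+T_{c_-}(\xi)&\text{over }D_-.
\end{cases}
\end{equation}
On an annulus around each boundary circle, $f_s$ is close to $z$, and $z$ has no critical points.
So there is a unique holomorphic embedding $g_s$ of the annulus, close to the identity, with $z\circ g_s=f_s$.
Glue the disks back to $X^\circ$ by the maps $g_s$.

This gives a holomorphic family of smooth curves $X_s$ of genus $8$ over $B$.
Each $X_s$ contains $X^\circ$, and has the marked points $p\in X^\circ$ and $q=\{\zeta=0\}$.
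It carries a meromorphic function $f_s$, equal to $z$ on $X^\circ$.
The polar divisor of $f_s$ is $10p+2q$ if $b\ne0$, and $10p$ if $b=0$.
The map $\tau^5$ on $X^\circ$ extends to an involution $\iota$ of $X_s$, which preserves $f_s$ and fixes $p$ and $q$.

Restriction embeds $H^1(X_s)$ in $H^1(X^\circ)$, as the classes which vanish on the boundary circles.
This identifies the groups $H^1(X_s)$ with each other by parallel transport.
We regard $\theta$ and $H$ as defined on all of them.

\paragraph{The two extra sheets.}
The function $h=y^5/(1-z^2)^2$ is a square root of $z$ on $X^\circ$.
It equals $\zeta^5$ over $\partial D_0$ and $\pm t^{-5}$ near $p$.
Let $R^+$ be the polynomial part of $R_{a,b}$.
For $P\in X^\circ$ consider the equation
\[
\zeta\left(1-\frac{R^+(\zeta)}{h(P)^2}\right)^{1/2}=\frac{b}{h(P)}.
\]
The function $1/h$ is holomorphic and bounded on $X^\circ$.
By the implicit function theorem there is a unique small solution $\zeta=n(P)$, holomorphic in $s$ and $P$, and
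\begin{equation}
\label{eqn:n}
n(P)=\frac{b}{h(P)}\,\bigl(1+O(|s|)\bigr)
\end{equation}
uniformly in $P$.

We view $n$ as a map from $X^\circ$ to the disk around $q$ in $X_s$.
If $b=0$ it is constant.
If $b\neq0$, squaring the equation shows that $f_s\circ n=f_s$.
For $P\neq p$ the fiber of $f_s$ through $P$ then consists of the ten points $\tau^jP$ and the two points $n(P)$ and $n(\tau P)$.

\subsection{The endomorphism persists}

\begin{theorem}
\label{thm:RM}
For every $s\in B$, the operator $\theta$ preserves $H^{1,0}(X_s)$.
If $\sigma$ is a holomorphic $1$-form on $X_s$, then on $X^\circ$ we have
\begin{equation}
\label{eqn:hecke}
\theta\sigma=\sum_{j=\pm1,\pm2}(\tau^j)^*\sigma+n^*\sigma .
\end{equation}
\end{theorem}

\begin{proof}
Both assertions are closed conditions on $s$, so we may assume $b\ne0$.
The proof has two steps.
We first give each regular fiber of $f_s$ the structure of an icosahedron, and then sum over neighbors.

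\emph{Step 1.}
For $P\in X^\circ\setminus\{p\}$, label the point $\tau^jP$ by $j$, the point $n(P)$ by $N$, and the point $n(\tau P)$ by $S$.
Since $n\circ\tau^2=n$, the resulting adjacency relation does not depend on the choice of $P$ in its fiber.
The neighbors of $P$ are
\begin{equation}
\label{eqn:neighbors}
\tau^{\pm1}P,\quad\tau^{\pm2}P,\quad n(P).
\end{equation}
We must extend this relation, in a locally constant way, to the regular fibers over the three disks.

Over $D_0$ the fibers are those of $R_{a,b}$, which are already icosahedra.
We check that the two structures agree over $\partial D_0$.
Let $P\in\partial X^\circ$ have coordinate $\zeta_P$ on $X_0$.
The quotient map $\bC^3\to\bC^3/W$ is open, so there is a point $x$ close to $(0,\zeta_P,0)$ with invariants $(a,b,\zeta_P^{10})$.
The root $\ell_j(x)$ is close to $\epsilon^j\zeta_P$, so it is glued to $\tau^jP$.
The product $\ell_0\ell_2\ell_4\ell_6\ell_8(x)$ is close to $\zeta_P^5=h(P)$.
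By the definition of $b$, the ratio of $\ell_N(x)$ to $b/h(P)$ is close to $1$.
Comparing with \eqref{eqn:n} gives $\ell_N(x)=n(P)$, as required.

Over $D_\pm$ it suffices to check that the monodromy inside the disk preserves adjacency.
The sheets $N$ and $S$ are unramified over the disk, so they are fixed.
The five even labels lie in one of the two disks above $D_\pm$.
On this disk $\tau^2$ multiplies $\xi$ by a primitive fifth root of unity, so the label is an affine function of the index $m$ in the pentagon model.
Each monodromy element therefore acts on the even labels by $j\mapsto\pm j+2k$.
It commutes with $\iota$, which sends $j$ to $j+5$, so it acts on the odd labels by the same formula.
Such a permutation is a symmetry of the icosahedron.

\emph{Step 2.}
Given a holomorphic form $\sigma$, define a form $\Theta\sigma$ on the union of the regular fibers by
\[
\frac{\Theta\sigma}{df_s}(P)=\sum_{P'\text{ adjacent to }P}\frac{\sigma}{df_s}(P').
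\]
It is holomorphic and square-integrable, so it extends holomorphically to $X_s$.
By \eqref{eqn:neighbors}, its restriction to $X^\circ$ is the right side of \eqref{eqn:hecke}.

The map $n$ takes values in a disk, so $n^*\sigma$ is exact on $X^\circ$.
Thus $[\Theta\sigma]$ and $\theta[\sigma]$ have the same restriction to $X^\circ$, and are equal.
\end{proof}

\section{The orbit closure}
\label{sec:closure}

We now prove the results stated in the introduction.
We first locate the eigenforms of the family which lie in $\cH(12,2)$, and then show that their periods fill an open set.

\subsection{Eigenforms with two zeros}

\paragraph{Setup.}
By Theorem~\ref{thm:RM} the space $H$ is a Hodge substructure of $H^1(X_s)$.
The planes $V_s=H\cap H^{1,0}(X_s)$ form a holomorphic vector bundle over $B$.
Its total space $\cV$ has dimension $7$ and contains the point $(0,\omega_0)$.

A form $\sigma\in V_s$ is odd under $\iota$.
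Its expansions at $q$ and, in the coordinate \eqref{eqn:t}, at $p$ are therefore
\[
\sigma=\bigl(\sigma_q+O(\zeta^2)\bigr)\,d\zeta,\qquad
\sigma=\sum_{k\ge1\text{ odd}}\sigma_k\,t^k\,\frac{dt}t .
\]
The coefficients are holomorphic functions on $\cV$.
Let $Z$ be the germ at $(0,\omega_0)$ of the subset
\begin{equation}
\label{eqn:Z}
\sigma_q=\sigma_3=\sigma_7=0 .
\end{equation}

\begin{proposition}
\label{prop:zeros}
For $(s,\sigma)\in Z$ the divisor of $\sigma$ is $12p+2q$, and $(X_s,\sigma)\in\cN$.
\end{proposition}

\begin{proof}
Since $\sigma_q=0$, near $q$ the form $\sigma$ has a primitive which is $O(\zeta^3)$.
By \eqref{eqn:n} we have $n=O(t^5)$ near $p$.
Therefore $n^*\sigma=O(t^{15})\,dt/t$.

Substitute $\theta\sigma=-\sqrt5\,\sigma$ in \eqref{eqn:hecke} and compare coefficients.
Using $t\circ\tau=\epsilon t$ we find
\[
(\theta_k+\sqrt5)\,\sigma_k=0\qquad\text{for }k<15 .
\]
By \eqref{eqn:thetak} this gives $\sigma_1=\sigma_5=\sigma_9=\sigma_{11}=0$.
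Together with \eqref{eqn:Z}, it shows that $\sigma$ vanishes to order at least $12$ at $p$ and at least $2$ at $q$.
As $2g-2=14$, there are no further zeros.
The pair $(\iota,\theta)$ satisfies Definition~\ref{def:N}, by Proposition~\ref{prop:H} and Theorem~\ref{thm:RM}.
\end{proof}

The germ $Z$ is cut out by three equations, so its dimension is at least $4$.
The following more precise statement also shows that the extra sheets are really present.

\begin{proposition}
\label{prop:smooth}
The germ $Z$ is smooth of dimension $4$, and $b$ does not vanish identically on it.
\end{proposition}

\begin{proof}
We exhibit three tangent vectors to $\cV$ at $(0,\omega_0)$, all killed by $db$, on which the Jacobian matrix of $(\sigma_3,\sigma_q,\sigma_7)$ is diagonal and invertible.
This shows that $d\sigma_3,d\sigma_q,d\sigma_7,db$ are linearly independent.

The first vector is $z\omega_0$, tangent to the fiber.
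This form has $\sigma_3\neq0$ and $\sigma_q=\sigma_7=0$.

For the other two, take a path $(s,\sigma)$ in $\cV$ through $(0,\omega_0)$.
Let $\dot f$ be the derivative of \eqref{eqn:fs}.
Let $\dot\sigma$ be the derivative of the form on $X^\circ$, and $\dot\sigma_{\rm disk}$ its derivative on one of the disks.
The gluing maps have derivative $\dot f\,\partial/\partial z$, so
\begin{equation}
\label{eqn:variation}
\dot\sigma_{\rm disk}=\dot\sigma+d\bigl(\dot f\,\omega_0/dz\bigr).
\end{equation}
The left side is holomorphic.
Thus $\dot\sigma$ extends to a meromorphic form on $X_0$, with polar parts prescribed by \eqref{eqn:variation} and class in $H$.
By changing the lift of the path $s$ to $\cV$ we may add any element of $V_0$ to $\dot\sigma$.
Hence $\dot\sigma$ can be any form with these polar parts and with class in $H$.

Move first in the direction of $a$.
The polynomials $e_4,e_6,e_8$ have no term linear in $a$ alone, so $\dot f=\zeta^8$.
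Since $\omega_0=(10\zeta^2+\cdots)\,d\zeta$, we get $\dot f\omega_0/dz=\zeta+\cdots$, which is holomorphic.
Take $\dot\sigma=0$.
Then $\sigma_q$ has derivative $1$, while $\sigma_3$ and $\sigma_7$ have derivative $0$.

Move next in the direction of $c_+$.
Now $\dot f=-5\xi^3$ on the two disks over $D_+$, and $\dot f\omega_0/dz$ has a simple pole at each of their centers.
So $\dot\sigma$ is odd and has double poles without residue at these two points.
The form
\[
\eta=\frac{y^7\,dz}{z(1-z)^4(1+z)^3}
\]
is also odd, with exactly these poles and no residues.
Its class lies in $H^1_7\subset H$.
Take $\dot\sigma$ to be the appropriate nonzero multiple of $\eta$.
The form $\eta$ vanishes to order exactly $6$ at both $p$ and $q$.
So $\sigma_7$ has nonzero derivative, while $\sigma_3$ and $\sigma_q$ have derivative $0$.
\end{proof}

\subsection{The period map}

\begin{proposition}
\label{prop:open}
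The map $Z\to H$ given by $(s,\sigma)\mapsto[\sigma]$ is open.
\end{proposition}

\begin{proof}
Source and target are smooth of dimension $4$.
It is therefore enough to show that $(0,\omega_0)$ is the only point of the germ $Z$ which maps to $[\omega_0]$.

Suppose $[\sigma]=[\omega_0]$.
By the splitting of \eqref{eqn:ses} the relative periods agree as well.
Since these are local coordinates on the stratum, there is an isomorphism $(X_s,\sigma)\cong(X_0,\omega_0)$ which respects the identification of cohomology.
It preserves $p$ and $q$, and it takes $V_s$ to $V_0$.

We claim that $f_s\sigma\in V_s$.
This form is holomorphic, since the poles of $f_s$ are bounded by $12p+2q$.
The right side of \eqref{eqn:hecke} commutes with multiplication by $f_s$: we have $f_s\circ\tau=f_s$ on $X^\circ$, and either $f_s\circ n=f_s$ or $n$ is constant.
So $\theta(f_s\sigma)=-\sqrt5f_s\sigma$, as claimed.

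By Proposition~\ref{prop:H}, the isomorphism takes $f_s$ to a nonconstant affine function of $z$.
We can now read off the parameters.
\begin{itemize}
\item The function $z$ has no pole at $q$, so $b=0$.
\item It has local degree $10$ at $q$, so $a=0$.
\item It has no simple critical points, so $c_+=c_-=0$.
\item Its value at $q$ is the midpoint of its other two finite critical values, so $d=0$.
\end{itemize}
Hence $s=0$ and $\sigma=\omega_0$.
\end{proof}

\begin{theorem}
\label{thm:main}
The orbit closure $\cM$ of $(X_0,\omega_0)$ is a $4$-dimensional irreducible component of $\cN$.
It contains the image of $Z$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:zeros} and~\ref{prop:open}, the image of $Z$ lies in $\cN$ and is a neighborhood of $\omega_0$ in the subspace $T(\iota,\theta)$.
Let $\cM'$ be the irreducible component of $\cN$ which contains it.
By Proposition~\ref{prop:criterion}, $\cM'$ is an affine invariant manifold of dimension $4$.
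In particular $\cM\subseteq\cM'$.

By \cite{EMM} the orbit closure $\cM$ is itself an affine invariant manifold.
Its tangent space at a smooth point lies in one of the subspaces $T(\iota,\theta)$, so it injects into absolute cohomology.
The image is symplectic by \cite{AEM}, so $\dim\cM$ is $2$ or $4$.
An affine invariant manifold of dimension $2$ is a closed orbit, which Proposition~\ref{prop:not_closed} excludes.
Since $\cM'$ is irreducible, $\cM=\cM'$.
\end{proof}

\subsection{Consequences}
\label{subsec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:intro_main}]
The dimension, rank and field of definition are given by Theorem~\ref{thm:main} and Proposition~\ref{prop:criterion}.

Suppose $(X,\omega)\in\cM$ is a translation cover of $(X',\omega')$.
If $X'$ is a torus, then $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ span a rational plane in $H$.
This is impossible, as $H$ has no nonzero rational vectors.
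Otherwise $\omega'$ has a zero, of cone angle $2\pi m$ with $m>1$.
Each of its preimages is a zero of $\omega$ whose cone angle is a multiple of $2\pi m$.
The cone angles of $\omega$ are $2\pi\cdot13$ and $2\pi\cdot3$, and $13$ and $3$ are distinct primes.
So there is a single preimage, it is unramified, and the cover has degree $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro_ico}]
The topological type of $\alpha/\omega$, together with its pole orders, is constant on a Zariski open subset of $\cM$.
By Propositions~\ref{prop:smooth} and~\ref{prop:open}, this subset contains the image of a point $(s,\sigma)\in Z$ with $b\neq0$.
We saw above that $V_s$ is spanned by $\sigma$ and $f_s\sigma$.
So we may take $\alpha/\omega=f_s$, which has polar divisor $10p+2q$.

By Step 1 in the proof of Theorem~\ref{thm:RM}, the monodromy group is a subgroup of $W$ which is transitive on the vertices.
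The monodromy at infinity has order $10$, so its fifth power is $-1$.
The image of the group in $A_5$ is transitive on the six axes and contains an element of order $5$.
Its order is thus divisible by $30$, and it equals $A_5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quad}]
For $u\in\bC\setminus\{0,-1\}$ consider the translation surface
\[
y^{10}=z(1+z)^4(u-z)^4,\qquad \omega_u=\frac{y^3\,dz}{z(1+z)^2(u-z)^2}.
\]
By the Schwarz--Christoffel formula, the quadrilaterals unfold to scalar multiples of these forms with $u$ real.
For $u$ near $1$ the surface comes from a point of $Z$ with $s=(0,0,0,0,u-1)$.
Since $\cM$ is closed and algebraic, it contains the whole family.
As in the proof of Theorem~\ref{thm:main}, each orbit in $\cM$ is either closed or dense.

We check that $\cM$ has only finitely many closed orbits.
None of them is defined over $\bQ$, since $H$ has no rational vectors.
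By Eskin, Filip and Wright \cite{EFW}, all but finitely many such closed orbits in a stratum lie in a finite union of rank $2$ affine invariant manifolds defined over $\bQ$.
None of these manifolds contains $\cM$, because its tangent space would then project onto $H$.
By \cite{EMM} a closed invariant set is a finite union of affine invariant manifolds.
So each of them meets $\cM$ in finitely many closed orbits.

A closed orbit is algebraic \cite{Filip}, and by Proposition~\ref{prop:not_closed} it does not contain the surface with $u=1$.
It therefore accounts for only finitely many values of $u$.
\end{proof}

\end{document}
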